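# The Euler characteristic of a manifold with almost nonnegative curvature operator is nonnegative

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $K$-homology class of the Euler characteristic operator of a closed manifold $M$ is determined by the integer $\chi(M)$. We bound this integer from below by an integral of the negative part of the curvature operator. No upper bound on curvature and no lower bound on volume is needed. It follows that manifolds with almost nonnegative curvature operator have $\chi(M)\ge0$, which answers a question of Herrmann, Sebastian and Tuschmann. We also show that their Euler characteristic and signature are computed by the invariants of a closed subgroup of $O(n)$. As a consequence, $\mathbb{CP}^2\#\mathbb{CP}^2$, which has nonnegative sectional curvature, does not have almost nonnegative curvature operator.

*Keywords:* Euler characteristic operator, curvature operator, Bochner technique, heat kernel, holonomy.
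*2020 MSC:* Primary 53C20; Secondary 19K56, 53C29, 58J20, 58J35.

---

Let $M^n$, $n\ge 2$, be a closed connected Riemannian manifold. The operator $D=d+d^*$ interchanges forms of even and odd degree, and its index for this grading is $\chi(M)$. Rosenberg [R] proved that its class in $KO_0(M)$ is just $\chi(M)$ times the class of a point. So whatever curvature has to say about this class is a statement about one integer, and twisting by a coefficient bundle only multiplies that integer by the rank. The classical problem about this integer is its sign. Hopf conjectured that $\chi(M)\ge0$ when the sectional curvature is nonnegative.

The curvature quantity best adapted to $D$ is the curvature operator $\mathcal R$ on $\Lambda^2TM$, normalized to be the identity on the unit sphere. Identify $\Lambda^2T_xM$ with $\mathfrak{so}(T_xM)$ by $(X\wedge Y)Z=\langle X,Z\rangle Y-\langle Y,Z\rangle X$, so that it acts on forms. Let $(\eta_\alpha)$ be an orthonormal basis. On $p$-forms we have $D^2=\Delta_p=\nabla^*\nabla+W_p$, where
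$$
\langle W_p\omega,\omega\rangle=\sum_{\alpha,\beta}\mathcal R_{\alpha\beta}\langle\eta_\alpha\omega,\eta_\beta\omega\rangle,
\qquad
\sum_\alpha|\eta_\alpha\omega|^2=p(n-p)|\omega|^2, \tag{1}
$$
and $W_1=\operatorname{Ric}$ [Po], [PW]. If $\mathcal R\ge0$, harmonic forms are parallel [GM], so $\chi(M)$ can be read off from the holonomy group (see [Go] for an extension). In that case the Gauss–Bonnet integrand is nonnegative [BK], so $\chi(M)\ge0$.

One says that $M$ has *almost nonnegative curvature operator* if, for every $\varepsilon>0$, it carries a metric of diameter at most $1$ with $\mathcal R\ge-\varepsilon$. The Betti numbers of such a manifold are bounded by those of the torus [Bé]. The class includes all nilmanifolds, and also simply connected manifolds having no metric with $\mathcal R\ge0$ [HST]. Herrmann, Sebastian and Tuschmann asked whether $\chi(M)\ge0$ throughout this class [HST, Question 4.6].

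Several cases are known. If the volumes are bounded below, Ricci flow produces a metric with $\mathcal R\ge0$ [BCW]. If $\pi_1(M)$ is infinite, then $\chi(M)=0$ [FY]; see [HT] for an analytic approach. Cai [Cai] treats metrics whose curvature operator is also bounded above, and Huang and Zhang [HZ] prove vanishing and sign theorems under integral hypotheses. What remains is collapse with finite fundamental group and no upper curvature bound. There the Gauss–Bonnet formula is of no use, because it multiplies the small negative eigenvalues of $\mathcal R$ by uncontrolled positive ones.

We answer the question in general, by means of an inequality that holds for every metric. For surfaces, letting $r\to0$ in it recovers, up to the constant, the bound given by the Gauss–Bonnet theorem.

**Theorem 1.** *Let $\kappa(x)$ be the least number $\ge0$ with $\mathcal R_x\ge-\kappa(x)$, and let $K=\max\kappa$. Then for every $r>0$,*
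$$
\chi(M)\;\ge\;-\,n^2\,4^n\,e^{3n^2Kr^2}\,r^2\int_M\frac{\kappa(x)}{\operatorname{vol}B(x,r)}\,dx .
$$
*The same lower bound holds for the Euler characteristic of the fixed point set of any isometry of $M$. In particular, all these Euler characteristics are nonnegative if*
$$
\operatorname{diam}(M)^2\,\mathcal R\ \ge\ -\frac1{n^2\,4^{n+1}} .
$$

Fixed point sets are of interest here because the equivariant version of the class of $D$ is built from them [LR]. Taking $r=\operatorname{diam}M$ also shows that, given any bounds on $K$ and the diameter, it is enough for the *average* of $\kappa$ to be small.

Our second result weakens the curvature hypothesis and explains what $\chi(M)$ is counting. Below, $dh$ denotes Haar measure of total mass $1$.

**Theorem 2.** *For each $n$ there is an $\varepsilon(n)>0$ such that the following hold whenever $\operatorname{diam}M^n\le1$.*

(a) *If $W_p\ge-\varepsilon(n)$ for all odd $p$, then $\chi(M)\ge0$.*

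(b) *If $W_p\ge-\varepsilon(n)$ for all $p$, then there is a closed subgroup $H\subset O(n)$ such that the numbers $v_p=\dim(\Lambda^p\mathbb R^n)^H$ satisfy*
$$\sum_p\bigl(v_p-b_p(M)\bigr)z^p=(1+z)\,Q(z),$$
*where $Q$ is a polynomial with nonnegative integer coefficients. In particular,*
$$\chi(M)=\int_H\det(1-h)\,dh .$$

(c) *Suppose in* (b) *that $M$ is oriented and $4\mid n$. Then $H$ can be chosen in $SO(n)$, and so that in addition*
$$\operatorname{sign}(M)=\dim(\Lambda_+)^H-\dim(\Lambda_-)^H,$$
*where $\Lambda^{n/2}\mathbb R^n=\Lambda_+\oplus\Lambda_-$ is the decomposition given by the $*$-operator. Moreover $\operatorname{sign}(M)^2\le2^n\chi(M)$, and if $M$ is spin, then $\widehat A(M)^2\le\chi(M)$.*

By (1), these hypotheses hold if $\mathcal R$ is almost nonnegative. By [PW], they even hold if only the sum of the lowest $\lceil n/2\rceil$ eigenvalues of $\mathcal R$ is almost nonnegative.

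**Corollary.** *Let $M$ have almost nonnegative curvature operator. Then $\chi(M)\ge0$. If $M$ is oriented and $\chi(M)=0$, then its signature vanishes, as does its $\widehat A$-genus if $M$ is spin. If $M$ is an oriented $4$-manifold with $\chi(M)\ne0$, then $b_2^\pm(M)\in\{0,1,3\}$. Thus $\mathbb{CP}^2\#\mathbb{CP}^2$ does not have almost nonnegative curvature operator.*

Cheeger [Ch] constructed a metric of nonnegative sectional curvature on $\mathbb{CP}^2\#\mathbb{CP}^2$. I know of no earlier example separating that condition from almost nonnegativity of the curvature operator.

Both theorems rest on the elementary fact that
$$
\sum_p(-1)^p\operatorname{tr}\Lambda^p(h)=\det(1-h)\ge0\qquad\text{for all }h\in O(n). \tag{2}
$$
Indeed, each real eigenvalue of $h$ contributes a factor $0$ or $2$, and each pair of conjugate eigenvalues $\lambda,\bar\lambda$ contributes $|1-\lambda|^2$. The task is therefore to average (2) against a *positive* measure on $O(n)$.

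Two preliminary results are needed. The first produces such a measure by absorbing the curvature term of (1) into a scalar operator on the frame bundle. Lifts of this kind are familiar in stochastic analysis, from the work of Malliavin and of Elworthy, Le Jan and Li [ELL]. We write $p^a_t$ for the heat kernel of $\Delta_0-a\kappa$ on $M$, and $p_t=p_t^0$.

**Proposition.** *Let $\kappa\ge0$ be any smooth function with $\mathcal R+\kappa>0$ everywhere. Fix $t>0$ and an isometry $\varphi$ of $M$. There are finite positive measures $\mu_a$ on $O(n)$, for $a\ge0$, which increase with $a$ and satisfy*
$$
\mu_a\bigl(O(n)\bigr)=\int_Mp^a_t(\varphi x,x)\,dx,
\qquad
\operatorname{Tr}\bigl(\varphi^*e^{-t\Delta_p}\bigr)=\int_{O(n)}\operatorname{tr}\Lambda^p(h)\,d\mu_{p(n-p)}(h).
$$

*Proof.* Let $P$ be the bundle of linear isometries $u:\mathbb R^n\to T_xM$. Give it the measure $du$ obtained from Riemannian measure on $M$ and Haar measure on the fibers. For a function $F$ on $P$, let $d_{\rm hor}F$ be its horizontal differential. For $\eta\in\mathfrak{so}(T_xM)$, put
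$$(\eta F)(u)=\tfrac{d}{ds}\big|_{s=0}F(e^{s\eta}u).$$
Consider the quadratic form
$$
q(F)=\int_P\Bigl(|d_{\rm hor}F|^2+\sum_{\alpha,\beta}(\mathcal R+\kappa)_{\alpha\beta}\,(\eta_\alpha F)(\eta_\beta F)\Bigr)du .
$$
The integrand does not depend on the basis $(\eta_\alpha)$. Since $\mathcal R+\kappa>0$, it is a positive definite quadratic form in $dF$. So $q$ defines a self-adjoint elliptic operator $L$ of second order on $P$, with $L1=0$. This operator commutes with the right action of $O(n)$. The heat kernel $k^a_t(u,u')$ of $L-a\kappa$ is smooth. By the maximum principle it is nonnegative and increases with $a$.

A $p$-form $\omega$ corresponds to the function $F(u)=u^{-1}\omega$ with values in $\Lambda^p\mathbb R^n$. The functions so obtained make up the image of the projection
$$(\Pi F)(u)=\int_{O(n)}\Lambda^p(h)\,F(uh)\,dh .$$
Let $L$ act componentwise on vector-valued functions, so that it commutes with $\Pi$. For $F=u^{-1}\omega$ we have $|d_{\rm hor}F|=|\nabla\omega|$ and $\eta F=-u^{-1}(\eta\omega)$. Hence (1) gives
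$$q(F)=\bigl\langle(\Delta_p+p(n-p)\kappa)\,\omega,\,\omega\bigr\rangle .$$
Thus $L-p(n-p)\kappa$ restricts to $\Delta_p$ on the image of $\Pi$.

Pullback of forms by $\varphi$ corresponds to composition with $\hat\varphi(u)=d\varphi\circ u$, and this also commutes with $\Pi$. The operator $\Pi\,\hat\varphi^*e^{-t(L-a\kappa)}$ has the smooth kernel
$$\int_{O(n)}k^a_t(\hat\varphi(u)h,u')\,\Lambda^p(h)\,dh .$$
Its trace is therefore $\int\operatorname{tr}\Lambda^p(h)\,d\mu_a(h)$, where
$$d\mu_a(h)=\Bigl(\int_Pk^a_t(\hat\varphi(u)h,u)\,du\Bigr)dh .$$
Taking $a=p(n-p)$ gives the second formula. Taking $p=0$, with $a$ arbitrary, gives the first. ∎

The second result collects the estimates we need for the scalar heat kernel. They all follow from the Harnack inequality of Li and Yau [LY], [Da, §5.3], which we use in the following form. If $\operatorname{Ric}\ge-k$, with $k\ge0$, and $d(x,y)\le r$, then for all $z$,
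$$
p_{r^2}(x,z)\le C\,p_{2r^2}(y,z),\qquad C=2^n e^{1/2+2nkr^2}. \tag{3}
$$

**Lemma 1.** *Suppose $\operatorname{Ric}\ge-k$, and let $C$ be as in* (3).

(i) *$p_{r^2}(x,z)\le C/\operatorname{vol}B(x,r)$ for all $x$ and $z$.*

*If moreover $\operatorname{diam}M\le r=1$, then:*

(ii) *The first nonzero eigenvalue of $\Delta_0$ is at least $1/(2C)$.*

(iii) *If $f\ge0$ is smooth and $\Delta_0f\le bf$ for a constant $b$, then $\sup f\le Ce^b(\operatorname{vol}M)^{-1}\int_Mf$.*

*Proof.* For (i), integrate (3) over $y\in B(x,r)$.

For (ii), integrate (3) over $x\in M$ to get $p_2\ge1/(C\operatorname{vol}M)$. On functions of mean zero, $e^{-2\Delta_0}$ is also given by the kernel $p_2-1/(C\operatorname{vol}M)$. This kernel is nonnegative, with integral $1-1/C$ in each variable. Apply it to an eigenfunction with eigenvalue $\lambda>0$ and compare sup norms. We get $e^{-2\lambda}\le1-1/C$, so $\lambda\ge1/(2C)$.

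For (iii), the maximum principle gives $f\le e^b\,e^{-\Delta_0}f$, and (i) applies. ∎

*Proof of Theorem 1.* Let $\varphi$ be an isometry, possibly the identity. To begin with, let $\kappa$ be a smooth function as in the Proposition. The Euler characteristic of the fixed point set $M^\varphi$ equals the Lefschetz number of $\varphi$. So the McKean–Singer formula and the Proposition give, for every $t>0$,
$$
\begin{aligned}
\chi(M^\varphi)&=\sum_p(-1)^p\operatorname{Tr}\bigl(\varphi^*e^{-t\Delta_p}\bigr)\\
&=\int\det(1-h)\,d\mu_0+\sum_p(-1)^p\int\operatorname{tr}\Lambda^p(h)\,d\bigl(\mu_{p(n-p)}-\mu_0\bigr).
\end{aligned}
$$
The first term is nonnegative by (2). It is the only term that sees the positive eigenvalues of $\mathcal R$ in an uncontrolled way, and we simply discard it.

Put $c=n^2/4$. Then $0\le\mu_{p(n-p)}-\mu_0\le\mu_c-\mu_0$ and $|\operatorname{tr}\Lambda^p(h)|\le\binom np$. Hence
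$$
\chi(M^\varphi)\ge-2^n\int_M\bigl(p_t^c-p_t\bigr)(\varphi x,x)\,dx. \tag{4}
$$
Duhamel's formula, together with $p_s^c\le e^{cs\max\kappa}p_s$, gives
$$
\bigl(p_t^c-p_t\bigr)(\varphi x,x)\le c\,e^{ct\max\kappa}\int_0^t\!\!\int_Mp_s(\varphi x,y)\,\kappa(y)\,p_{t-s}(y,x)\,dy\,ds .
$$
Now integrate over $x$, using $p_s(\varphi x,y)=p_s(x,\varphi^{-1}y)$ and the semigroup property. Then (4) becomes
$$
\chi(M^\varphi)\ge-2^n\,c\,t\,e^{ct\max\kappa}\int_M\kappa(y)\,p_t(y,\varphi^{-1}y)\,dy. \tag{5}
$$

The function $\kappa$ of the theorem is continuous, so it is a uniform limit of strictly larger smooth functions. Therefore (5) holds for it as well. Set $t=r^2$ and apply Lemma 1(i) with $k=(n-1)K$. The resulting constant is
$$
2^n\cdot\frac{n^2}{4}\,e^{n^2Kr^2/4}\cdot2^n\,e^{1/2+2n(n-1)Kr^2}\;\le\;n^2\,4^n\,e^{3n^2Kr^2},
$$
which proves the inequality.

Finally, take $r=\operatorname{diam}M$, so that the integral in the theorem is at most $K$. If $n^2Kr^2\le4^{-n-1}$, we obtain $\chi(M^\varphi)\ge-\frac14e^{3/64}>-1$. Since $\chi(M^\varphi)$ is an integer, it is nonnegative. ∎

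*Proof of Theorem 2.* Suppose that no $\varepsilon(n)$ works. Then there is a sequence $M_1,M_2,\dots$ of manifolds of diameter at most $1$, all violating the same assertion, such that $M_i$ satisfies its hypothesis with $\varepsilon=1/i$. In every case the hypothesis includes $p=1$. Thus $\operatorname{Ric}\ge-1/i$, and Lemma 1 applies with $k=1$ and a constant $C$ independent of $i$.

Let $G$ be $O(n)$, $SO(n)$ or $\operatorname{Spin}(n)$, according as the assertion concerns arbitrary, oriented or spin manifolds. Let $P_i\to M_i$ be the corresponding principal $G$-bundle, with its Levi-Civita connection. From now on all measures are normalized to have mass $1$. We fix a nonprincipal ultrafilter on $\mathbb N$ and take all limits along it. "Almost all $i$" means all $i$ in some member of the ultrafilter.

Let $U$ be a finite-dimensional unitary representation of $G$. Call a sequence of smooth sections $s_i$ of $P_i\times_GU$ *almost parallel* if
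$$\sup_i\|s_i\|_\infty<\infty\qquad\text{and}\qquad\lim\|\nabla s_i\|_2=0 .$$
Let $V(U)$ be the space of almost parallel sequences, modulo those with $\lim\|s_i\|_2=0$. It has the inner product $\lim\langle s_i,s_i'\rangle_{L^2}$.

The next lemma says that these spaces behave as if they came from a holonomy group. Relations between holonomy and almost parallel sections are studied, with other aims, in [BBC]. Our argument is the usual one from Tannaka–Krein duality.

**Lemma 2.** *There is a closed subgroup $H\subset G$ such that $\dim V(U)=\dim U^H$ for every $U$.*

*Proof of Lemma 2.* Consider sequences of functions $F_i\in C^\infty(P_i,\mathbb C)$ with the following properties:

1. $\sup_i\|F_i\|_\infty<\infty$;
2. $\lim\|d_{\rm hor}F_i\|_2=0$;
3. all the functions $g\mapsto F_i(ug)$ lie in one finite-dimensional bi-invariant subspace of $C(G)$, independent of $i$ and $u$.

These sequences form a commutative unital $*$-algebra on which $G$ acts. Those with $\lim\|F_i\|_2=0$ form an invariant $*$-ideal. Let $\mathcal A$ be the quotient. The formula $\tau(F)=\lim\int F_i$ defines a faithful invariant state on $\mathcal A$.

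Let $(c_j)$ be an orthonormal basis of the subspace in condition 3. Then
$$F_i(ug)=\sum_jc_j(g)F_i^j(u),\qquad F^j_i(u)=\int_GF_i(uh)\,\overline{c_j(h)}\,dh .$$
The sequences $(F_i^j)_i$ again satisfy conditions 1–3. So each element of $\mathcal A$ lies in a finite-dimensional continuous representation of $G$, and averaging over $G$ can be carried out on representatives. In particular,
$$V(U)=(\mathcal A\otimes U)^G .$$

An invariant element $F$ of $\mathcal A$ is represented by functions $f_i$ on $M_i$ with $\lim\|df_i\|_2=0$. Lemma 1(ii) gives $\lim\|f_i-\int f_i\|_2=0$, so $F=\tau(F)\cdot1$. Thus $\mathcal A^G=\mathbb C$.

By condition 1, $\mathcal A$ acts faithfully by bounded multiplication operators on its Hilbert space completion with respect to $\tau$. Its closure in operator norm is a commutative unital $C^*$-algebra $C(Y)$. The group $G$ acts isometrically on this algebra, and the action is continuous because it is so on $\mathcal A$.

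Averaging over $G$ sends the dense subalgebra $\mathcal A$ into $\mathbb C$, so $C(Y)^G=\mathbb C$. Invariant continuous functions separate the orbits of a compact group. Hence $Y$ is a single orbit $G/H$.

Each isotypic projection of $C(G/H)$ preserves $\mathcal A$ and has finite rank. By density, $\mathcal A$ contains all the isotypic components of $C(G/H)$. Frobenius reciprocity now gives
$$V(U)=\bigl(C(G/H)\otimes U\bigr)^G\cong U^H. \qquad∎$$

*Proof of Theorem 2 (continued).* Let $U$ range over the complexifications of the $\Lambda^p\mathbb R^n$. In case (c), include $\Lambda_\pm$, and in the spin case include the half-spin representations $S_\pm$ as well. On sections of $P_i\times_GU$ let $A_i$ be the Hodge Laplacian or, for $S_\pm$, the square of the Dirac operator. In each case
$$A_i=\nabla^*\nabla+B_i,\qquad\langle A_is,s\rangle_{L^2}\le n\|\nabla s\|_2^2 .$$
Here $B_i$ is $W_p$ on forms and one quarter of the scalar curvature on spinors.

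Choose almost parallel sequences representing an orthonormal basis of $V(U)$. Their Gram matrices tend to the identity, and the supremum of the Rayleigh quotient of $A_i$ on their span tends to $0$. By Lemma 2 and the min–max principle, the lowest $\dim U^H$ eigenvalues of $A_i$ tend to $0$.

Only finitely many $U$ are involved. So there are numbers $\lambda_i\ge0$ with $\lim\lambda_i=0$ such that the number $N_i(U)$ of eigenvalues of $A_i$ in $[0,\lambda_i]$, counted with multiplicity, satisfies
$$
N_i(U)\ge\dim U^H. \tag{6}
$$
No sign condition on $B_i$ has been used so far.

We claim that if $B_i\ge-n/i$ on the bundle associated with $U$, then
$$
N_i(U)=\dim U^H\quad\text{for almost all }i. \tag{7}
$$
If not, then for almost all $i$ we have $\lambda_i\le1$ and can choose $1+\dim U^H$ orthonormal eigensections with eigenvalues at most $\lambda_i$. For the remaining $i$, use zero sections. Each chosen eigensection $s$ satisfies
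$$\|\nabla s\|_2^2\le\lambda_i+\frac ni,\qquad
\Delta_0|s|^2\le2\operatorname{Re}\langle\nabla^*\nabla s,s\rangle\le2(1+n)|s|^2 .$$
By Lemma 1(iii), $\|s\|_\infty$ is bounded independently of $i$. We obtain $1+\dim U^H$ orthonormal elements of $V(U)$, contradicting Lemma 2. This proves (7).

The eigenforms with eigenvalue at most $\lambda_i$ span a subcomplex of the de Rham complex of $M_i$ with the same cohomology. Put $v_p=\dim(\Lambda^p\mathbb R^n)^H$, and let $\bar h$ denote the image of $h\in G$ in $O(n)$.

In case (a), apply (6) in even degrees and (7) in odd degrees. For almost all $i$, (2) gives
$$\chi(M_i)=\sum_p(-1)^pN_i(\Lambda^p)\ge\sum_p(-1)^pv_p=\int_H\det(1-\bar h)\,dh\ge0 .$$

In cases (b) and (c), (7) applies in every degree. So for almost all $i$ the subcomplex has dimension $v_p$ in degree $p$. This gives the polynomial identity in (b), the coefficients of $Q$ being the ranks of $d$ on the subcomplex. Setting $z=-1$ gives $\chi(M_i)=\int_H\det(1-\bar h)\,dh$.

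In case (c), the $*$-operator interchanges the exact and coexact parts of each nonzero eigenspace in degree $n/2$. Therefore $\operatorname{sign}(M_i)=N_i(\Lambda_+)-N_i(\Lambda_-)$. By (7), for almost all $i$,
$$\operatorname{sign}(M_i)=\dim(\Lambda_+)^H-\dim(\Lambda_-)^H=\int_H\bigl(\operatorname{tr}_{\Lambda_+}h-\operatorname{tr}_{\Lambda_-}h\bigr)\,dh .$$
In the spin case the scalar curvature is at least $-n/i$, so (7) applies to $S_\pm$. The Dirac operator matches up the nonzero eigenspaces on these two bundles, and the index theorem gives
$$\widehat A(M_i)=\int_H\bigl(\operatorname{tr}_{S_+}h-\operatorname{tr}_{S_-}h\bigr)\,dh .$$

Let $\theta_1,\dots,\theta_{n/2}$ be the rotation angles of $\bar h$. Up to sign, the two integrands are $\prod_j(e^{\sqrt{-1}\theta_j}-e^{-\sqrt{-1}\theta_j})$ and $\prod_j(e^{\sqrt{-1}\theta_j/2}-e^{-\sqrt{-1}\theta_j/2})$ [AS, §§5–6]. Their squared absolute values are, respectively,
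$$\det(1+\bar h)\det(1-\bar h)\le2^n\det(1-\bar h)\qquad\text{and}\qquad\det(1-\bar h).$$
The two inequalities in (c) follow from the Cauchy–Schwarz inequality.

In every case, then, almost all of the $M_i$ satisfy the assertion they were chosen to violate. This contradiction proves the theorem. ∎

*Proof of the Corollary.* The first statement follows from either theorem. The second follows from the inequalities in Theorem 2(c), since both genera vanish when $4\nmid n$.

Now let $M$ be an oriented $4$-manifold with $\chi(M)\ne0$, and take $H\subset SO(4)$ as in Theorem 2(c). If $H$ fixed a nonzero vector, $\det(1-h)$ would vanish on all of $H$, giving $\chi(M)=0$. Hence $v_1=v_3=0$, which forces $Q=0$ and $b_2=v_2$. Together with the signature formula, this gives $b_2^\pm=\dim(\Lambda_\pm)^H$.

The group $H$ acts on each of $\Lambda_\pm\cong\mathbb R^3$ by rotations, and a rotation fixing a plane pointwise is the identity. So these dimensions are $0$, $1$ or $3$. But $\mathbb{CP}^2\#\mathbb{CP}^2$ has $\chi=4$ and $b_2^+=2$. ∎

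**Remarks.** (i) If $M$ is covered by $N$ sets of diameter at most $r$, then the integral in Theorem 1 is at most $NK$. So for $\mathcal R\ge-1$ and $r\le1/n$ we get $\chi(M)\ge-C(n)Nr^2$. In particular, manifolds with $\mathcal R\ge-1$ that are sufficiently Gromov–Hausdorff close to a given interval or circle have $\chi\ge0$. For even $n\ge4$ the bound is sharp up to the constant, as one sees from the products of a small round $S^{n-2}$ with the finite covers of a fixed hyperbolic surface.

(ii) A condition on $W_1=\operatorname{Ric}$ alone does not suffice in Theorem 2(a). Connected sums of copies of $S^3\times S^3$ have positive Ricci curvature [SY], and their Euler characteristics are unbounded below.

(iii) The constant in Theorem 2, unlike that in Theorem 1, is not effective. We have not determined which groups $H$ occur, and so we do not settle whether simply connected manifolds with almost nonnegative curvature operator are rationally elliptic. Nor does the method reach Hopf's conjecture for sectional curvature, since the operator $L$ in the Proposition needs the positivity of $\mathcal R+\kappa$ on all of $\Lambda^2TM$.
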